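\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Top}{\mathrm{Top}}
\DeclareMathOperator*{\colim}{colim}

\title{Stable smoothing theory for bundles of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In fiber dimensions other than four, a smooth structure on a topological manifold bundle is equivalent to a vector bundle structure on its vertical tangent microbundle. We prove that this becomes true in dimension four after fiberwise connected sum with copies of $S^2\times S^2$. The base may have any dimension and the fiber may have any fundamental group. This extends the stabilization theorems of Wall, Lashof--Shaneson and Freedman--Quinn from single manifolds to families. In particular, tangentially homeomorphic smooth bundles of 4-manifolds are stably diffeomorphic.
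\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and outline}

A \emph{linearization} of a topological manifold bundle is a vector bundle structure on its vertical tangent microbundle. A \emph{tangential smoothing} of a linearized bundle is a fiberwise smooth structure together with a homotopy from the given linearization to the smooth one. Goette, Igusa and Williams \cite{GIW} compute the space of tangential smoothings after the fibers have been thickened by high dimensional disks. Their exotic structures depend on letting the smooth structure of the vertical boundary vary. If the fibers are closed, or the boundary is held fixed, classical smoothing theory \cite{BL}, \cite{KS} shows that this space is contractible in every fiber dimension except four. (See \cite{Jain}, where the absence of closed examples is credited to Randal-Williams.)

In dimension four the space can be empty or have infinitely many components, and gauge theory finds differences between smooth and topological bundles over bases of every dimension \cite{Ru}, \cite{KKN}, \cite{AR}. For a single manifold the remedy is connected sum with $S^2\times S^2$. This is the content of theorems of Wall \cite{Wall}, Lashof--Shaneson \cite{LS}, Gompf \cite{Gompf} and Freedman--Quinn \cite[8.6]{FQ}. With one parameter there are stable isotopy theorems for diffeomorphisms \cite{Quinn}, \cite{GGHKP}, \cite{Gabai}, \cite{OPR} and for surfaces \cite{CK}, \cite{GOP}. We know of no earlier result of this kind for an arbitrary number of parameters.

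Here we prove the stabilization theorem for all families. It says that every failure of smoothing theory in dimension four is unstable.

\subsection{Main results}

Let $E\to B$ be a topological bundle over a compact polyhedron whose fiber $X$ is a compact connected 4-manifold. We do not assume that $X$ is orientable or simply connected. To have a place to stabilize, we assume that the vertical boundary contains a trivial bundle $B\times S^3$. This includes bundles with closed fibers and a trivial subbundle $B\times D^4$, whose interior we delete. Let $H$ be $S^2\times S^2$ minus two open disks. Attaching $g$ copies of $B\times H$ to $B\times S^3$, end to end, gives a bundle $E_g$ with fiber
\[
X_g\cong X\# g(S^2\times S^2).
\]

Fix a fiberwise smooth structure near the vertical boundary of $E$, standard near $B\times S^3$, and a linearization of $E$ which extends it. Both pass to $E_g$. Let $\cS_B(E_g)$ be the space of tangential smoothings of $E_g$ relative to the vertical boundary.

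\begin{mainthm}\label{A}
The space $\colim_g\cS_B(E_g)$ is nonempty and weakly contractible.
\end{mainthm}

A fiberwise homeomorphism of smooth bundles is \emph{tangential} if it preserves the linearizations up to homotopy, here relative to the vertical boundary. On components, Theorem \ref{A} gives Wall's theorem for families.

\begin{maincor}\label{B}
\begin{enumerate}
\item For large $g$, the bundle $E_g$ has a fiberwise smooth structure which extends the given one near the boundary and induces the given linearization up to homotopy.
\item Suppose that $E,E'$ are smooth and $f:E\to E'$ is a fiberwise tangential homeomorphism which is a diffeomorphism near the boundary. For large $g$, the extension $E_g\to E'_g$ of $f$ by the identity is fiberwise isotopic, relative to the boundary, to a diffeomorphism.
\end{enumerate}
\end{maincor}

When $B$ is a point we obtain the stable form of Morlet's theorem in dimension four.

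\begin{maincor}\label{C}
For smooth $X$ there is a weak homotopy equivalence
\[
\colim_g\coprod_{\sigma}\mathrm{Homeo}_\partial(X_g)/\mathrm{Diff}_\partial(X_g,\sigma)\ \simeq\ \colim_g\Gamma_\partial\big(X_g;\Top(4)/O(4)\big).
\]
Here $\sigma$ runs over the smooth structures on $X_g$, up to diffeomorphism relative to the boundary, and $\Gamma_\partial$ is the space of sections, fixed on the boundary, of the bundle with fiber $\Top(4)/O(4)$ associated to $TX_g$.
\end{maincor}

The right hand side is far from trivial: Lin and Xie \cite{LX} use Watanabe's disk bundles \cite{Wat} to find rational homotopy in $\Top(4)/O(4)$.

There is also a statement for submanifolds. Embeddings of a compact 4-manifold $N$ are understood to extend over an external collar and to land in the interior.

\begin{maincor}\label{D}
Let $X$ and $N$ be smooth. Let $e_t:N\to X$, $t\in D^k$, be a family of topological embeddings with connected complements, which over $S^{k-1}$ is a family of smooth embeddings. It is isotopic in some $X_g$, relative to $S^{k-1}$, to a family of smooth embeddings if and only if the family of linearizations $e_t^*TX$ of $N$ is homotopic to $TN$ relative to $S^{k-1}$.
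\end{maincor}

For example, let $N$ be a disk bundle over a closed surface $\Sigma$. The only nonzero homotopy group of $\Top(4)/O(4)$ in degrees $\le4$ is $\pi_3=\ZZ/2$ \cite[8.7A]{FQ}. So for $k\le2$ there is a single obstruction, in $H^{3-k}(\Sigma;\ZZ/2)$. The cases $k=0,1$ are the subject of \cite{CK} and \cite{GOP}.

Our proofs give no bound on $g$.

\subsection{Outline of paper}

There are two sections. Section \ref{sec1} contains the results which hold without stabilization.

(\ref{ss11}) \emph{Spaces of smoothings.} Smoothing theory holds for open 4-manifolds, provided that we allow families whose diffeomorphism type changes with the parameter. The rest of the paper is about moving through such families.

(\ref{ss12}) \emph{Microfibrations.} A lemma of Weiss \cite{Weiss} lets us do this by comparing one fiber at a time.

(\ref{ss13}) \emph{Smoothing near circles.} By embedding calculus, spaces of smooth circles do not notice the change of smooth structure. This observation is due to Arone--Szymik \cite{AS} and Knudsen--Kupers \cite{KK}. We deduce from it that deleting a circle does not change the space of tangential smoothings.

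Section \ref{sec2} treats manifolds with infinitely many summands $S^2\times S^2$.

(\ref{ss21}) \emph{Dual spheres.} In such a manifold we may also delete a 2-sphere which has a dual. The proof tubes two spheres together, as in Norman's trick \cite{Norman}.

(\ref{ss22}) \emph{Simply connected ends.} We use surgery and Wall's theorem to show that an exotic end $S^3\times\RR$ may be replaced by a standard one.

(\ref{ss23}) \emph{The main smoothing theorem.} We smooth the complement of a point, which creates a family of exotic ends, and then deform these ends back to the standard end.

(\ref{ss24}) \emph{Bundles and embeddings.} We deduce the results stated above.

\section{Smoothing theory}\label{sec1}

From now on $M$ is a topological 4-manifold without boundary and $I=[0,1]$. The parameter spaces $T$ and $Z$ are compact polyhedra. We call a pair of spaces $(Y,Y_0)$ \emph{trivial} if the inclusion is a weak equivalence. This means that every map $(D^k,S^{k-1})\to(Y,Y_0)$, $k\ge0$, can be compressed into $Y_0$.

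\subsection{Spaces of smoothings}\label{ss11}

\subsubsection{Genuine and formal smoothings}

Let $W$ be a space. A \emph{smoothing over $W$} of an open subset of $W\times M$ is a maximal atlas of charts to $W\times\RR^4$, commuting with projection to $W$, whose transition functions are smooth on each fiber and have continuous fiber derivatives of all orders. Smoothings pull back along maps of parameter spaces and along fiberwise homeomorphisms. They can be glued over finite unions of subpolyhedra. The smoothings of $\Delta^k\times M$ over $\Delta^k$ are the $k$-simplices of a Kan complex $\Sm(M)$. If $M$ is not compact, two vertices joined by an edge need not be diffeomorphic.

A \emph{formal smoothing} of $M$ over $T$ is the germ, along the diagonal, of a smoothing of $(T\times M)\times M$ over $T\times M$. So it assigns continuously to each $(t,x)$ the germ at $x$ of a smooth structure on $M$. Formal smoothings form a Kan complex $\Sm^f(M)$. They are the smooth structures on the tangent microbundle. Thus $\Sm^f(M)$ is equivalent to the space of linearizations, which is the space of sections of a bundle with fiber $\Top(4)/O(4)$ \cite[Essay V]{KS}. We use it as our model for that space.

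Taking germs embeds $\Sm(M)$ in $\Sm^f(M)$. A formal smoothing is \emph{genuine} on an open set if it comes from a smoothing there. A deformation $\xi_s$ of a formal smoothing which is defined only on an open set $U$ can be \emph{cut off}: choose $\rho:M\to I$ with support in $U$ and use the germ $\xi_{\rho(x)s}$ at the point $x$. This gives a deformation on all of $M$.

\begin{lem}[local triviality]\label{LT}
Let $r:T\to T_0$ be a retraction onto a subpolyhedron. Let $\sigma$ be a smoothing of a 4-manifold $U$ over $T$ and let $L\subseteq U$ be compact. For $t$ in a neighborhood of $T_0$ there is a continuous family of homeomorphisms $h_t$ of $U$, supported in a fixed compact set and equal to the identity over $T_0$, such that $h^*\sigma=r^*\sigma$ near $L$.
\end{lem}

\begin{proof}
Finitely many charts and bump functions give a map $\iota$ from a neighborhood of $T\times L$ to some $\RR^n$ which is a smooth embedding on each fiber. For $t$ near $T_0$, follow $\iota_{r(t)}$ by normal projection onto the image of $\iota_t$. This defines an embedding $j_t$ of a fixed neighborhood of $L$ in $U$ which is smooth from $\sigma_{r(t)}$ to $\sigma_t$. It is continuous in $t$, with all its derivatives, and it is the inclusion for $t\in T_0$.

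By Edwards and Kirby \cite[Theorem 5.1]{EK}, embeddings close to the inclusion agree near $L$ with homeomorphisms supported in a fixed compact set. These can be chosen continuously, with the identity assigned to the inclusion. Apply this to $j_t$.
\end{proof}

We use the following classical result.

\begin{thm}[smoothing of open manifolds]\label{open}
Let $A\subseteq M$ be a closed subset, possibly empty, such that every component of $M-A$ contains a ray which is proper in $M$. Fix a smoothing near $A$. Then the pair $(\Sm^f(M\ \mathrm{rel}\ A),\Sm(M\ \mathrm{rel}\ A))$ is trivial.
\end{thm}

This is the immersion theoretic part of smoothing theory \cite{Lashof}, \cite[Essay V]{KS}, which has no restriction on dimension. It is also a case of Gromov's theorem that a microflexible invariant sheaf on an open manifold satisfies the parametric $h$-principle \cite[2.2.2]{Gromov}. Indeed, the sheaf of smoothings is microflexible by Lemma \ref{LT}, and open 4-manifolds have handle decompositions since they are smoothable \cite[8.2]{FQ}.

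\subsubsection{Tangential smoothings}

\begin{defn}
A \emph{formal manifold} is a 4-manifold $M$ with a formal smoothing $\xi$ which is genuine outside a compact set. A \emph{tangential smoothing} of it is a path $\xi_s$, $s\in I$, of formal smoothings which is constant outside a compact set, with $\xi_0=\xi$ and $\xi_1$ genuine. Families of these form a Kan complex $\cS(M)$, possibly empty.
\end{defn}

Thus $\cS(M)$ is the homotopy fiber at $\xi$ of $\Sm_c(M)\to\Sm^f_c(M)$, where the subscript means equal to $\xi$ outside a compact set. When we call a subset of a formal manifold \emph{smooth}, we mean that $\xi$ is genuine near it and that it is a submanifold for that smooth structure.

Suppose that $M_0\subseteq M$ is open and $\xi$ is genuine near $M-M_0$. Then $M_0$ is a formal manifold, and $\cS(M_0)$ is the subspace of $\cS(M)$ of paths supported in $M_0$. A deformation of $\xi$ with compact support in $M_0$ does not change the homotopy type of the pair $(\cS(M),\cS(M_0))$.

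\subsection{Microfibrations}\label{ss12}

By a \emph{space $\cF$ over $Z$} we mean a rule assigning to each map $T\to Z$ a set of \emph{sections over $T$}, which pull back along continuous maps over $Z$ and glue over finite unions of subpolyhedra. The \emph{fiber} $\cF_z$ is the Kan complex of sections over the constant maps $\Delta^k\to z$. Put
\[
J=D^k\times0\cup S^{k-1}\times I\subseteq D^k\times I.
\]
We call $\cF$ a \emph{microfibration} if, for every $T\to Z$, each section over a subpolyhedron extends to a neighborhood. We call $\cF$ a \emph{fibration} if, for every $D^k\times I\to Z$, each section over $J$ extends to $D^k\times I$. As for Serre fibrations, subdivision shows that the second property is local on $Z$.

Part (1) of the next lemma is Weiss's \cite[Lemma 2.2]{Weiss}. We include the argument because our spaces have no topology.

\begin{lem}[comparison lemma]\label{compare}
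\begin{enumerate}
\item If a microfibration has nonempty, weakly contractible fibers, then every section over a subpolyhedron of $T$ extends to $T$.
\item Let $\phi:\cF\to\cG$ be a map of microfibrations over $Z$ which is a weak equivalence on each fiber. Then $\cF$ is a fibration if and only if $\cG$ is.
\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to extend from $\partial I^n$ to $I^n$. Let $n=1$. We can divide $I$ into intervals which have sections, with the prescribed values at $0$ and $1$. At a division point $z$, join the two values by a path in the fiber. This path and the section to the right of $z$ give a section over $z\times I\cup[z,z+\delta]\times1$. It extends to some $[z,z+\epsilon]\times I$, and the diagonal of that rectangle splices the two sections together.

For $n>1$, consider the space over $I$ whose sections over $T$ are the sections over $I^{n-1}\times T$ with the prescribed values on $\partial I^{n-1}\times T$. It is a microfibration, so it is enough to show that its fibers are weakly contractible. A map of $S^{j-1}$ into one of these fibers is a section over $I^{n-1}\times S^{j-1}$. Its extensions in the direction of $D^j$ form a microfibration over $I^{n-1}$ with weakly contractible fibers. By induction this has a section with the prescribed boundary values.

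(2) Let $g$ be a section of $\cG$ over $T$. Consider pairs consisting of a section $f$ of $\cF$ and a fiberwise homotopy from $\phi f$ to $g$. They form a microfibration over $T$, since we can extend first $f$ and then the homotopy. Its fibers are the homotopy fibers of $\phi$. By (1), $g$ lifts to $\cF$ up to fiberwise homotopy, relative to any lift given over a subpolyhedron. Hence $\cF$ is a fibration if $\cG$ is.

Conversely, suppose that $\cF$ is a fibration and $g$ is given over $J$. Extend $g$ to a closed collar of $J$, where it is homotopic to some $\phi f$. Extend $f$ to $D^k\times I$. Running through the homotopy as we cross the collar joins $g$ to $\phi f$.
\end{proof}

Let $\xi$ be a formal smoothing of $M$ over $Z$ which is genuine outside a compact subset of $M$. Let $\cS_Z(M)$ be the space over $Z$ whose sections over $T$ are the compactly supported deformations of the pull-back of $\xi$ to a genuine smoothing over $T$. Its fiber at $z$ is $\cS(M,\xi_z)$.

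\begin{lem}\label{micro}
$\cS_Z(M)$ is a microfibration. If $\xi$ is a constant family outside a compact subset of $M$, it is a fibration.
\end{lem}

\begin{proof}
Let $\eta$ be a section over $T_0\subseteq T$. Choose a deformation retraction $r_u$ of a regular neighborhood $T_1$ onto $T_0$, going from the identity to $r$, with $rr_u=r$.

Suppose first that $\xi$ is constant outside a compact set. Then the path $r_u^*\xi$ has compact support. Follow it by $r^*\eta$, giving the first path a duration which is positive off $T_0$ and zero on $T_0$. This extends $\eta$ over $T_1$. For the pair $(D^k\times I,J)$ we may take $T_1=T$.

In general, let $K$ be a compact neighborhood of the support of $\eta$ and of the set where $\xi$ is not genuine. Apply Lemma \ref{LT} near the frontier $L$ of $K$. After shrinking $T_1$ and changing coordinates by $h$, we have $\xi=r^*\xi$ near $L$. Then $r_u^*\xi$ is a constant path near $L$. So we can use the previous formula on $K$ and the constant path outside $K$.
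\end{proof}

\subsection{Smoothing near circles}\label{ss13}

\subsubsection{Embedding calculus}

For a smooth 4-manifold $U$, let $T_n(U)$ be the homotopy limit of the spaces of smooth embeddings $\Emb(O,U)$, where $O\subset S^1$ runs over the disjoint unions of at most $n$ open intervals. Since the codimension is three, the theorem of Goodwillie, Klein and Weiss \cite{GW}, \cite{GK} says that the connectivity of $\Emb(S^1,U)\to T_n(U)$ tends to infinity with $n$. It does not require $U$ to be compact.

\begin{prop}\label{circles}
Let $N$ be $D^4$ or $S^1\times D^3$. Let $U$ be homeomorphic to the interior of $N$ and let $\sigma$ be a smoothing of $U$ over $Z$. Then the space $\cE$ over $Z$ of smooth embeddings $N\to(U,\sigma_z)$ is a fibration.
\end{prop}

\begin{proof}
Lemma \ref{LT}, applied to a compact set containing the images of the embeddings, shows that $\cE$ is a microfibration.

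Fix $z_0\in Z$. Let $U'\subset U$ be a smaller concentric open ball or tube with compact closure, and give it the smooth structure $\sigma_{z_0}$. For $z$ near $z_0$, Lemma \ref{LT} gives homeomorphisms $h_z$ of $U$ which restrict to smooth embeddings
\[
j_z:U'\to(U,\sigma_z).
\]
These define a map to $\cE$ from the constant space with fiber $\Emb(N,U')$. By Lemma \ref{compare} it suffices to show that this map is a weak equivalence on each fiber.

The inclusion $U'\subset U$ is isotopic through topological embeddings to a homeomorphism. So $j_z$ induces weak equivalences on all spaces of ordered configurations of points. Being an open smooth embedding, it also induces weak equivalences on frame bundles and on spaces of configurations with a nonzero tangent vector at each point. The first fact settles the case $N=D^4$. The second says that $j_z$ is an equivalence on each $\Emb(O,-)$, hence on each $T_n$, hence on $\Emb(S^1,-)$. Finally, the homotopy fiber of $\Emb(S^1\times D^3,-)\to\Emb(S^1,-)$ is the space of normal framings, and $j_z$ preserves it.
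\end{proof}

\subsubsection{Thin subsets}

A compact subset $L$ of a formal manifold is \emph{thin} if it has arbitrarily small smooth compact neighborhoods whose components are diffeomorphic to $D^4$ or $S^1\times D^3$. Examples are smooth points and disks, and smooth circles and annuli with orientable neighborhoods.

\begin{thm}\label{thin}
If $L\subset M$ is thin, the pair $(\cS(M),\cS(M-L))$ is trivial.
\end{thm}

\begin{proof}
A map of $(D^k,S^{k-1})$ into this pair is a family $\xi_{t,s}$ over $Z=D^k\times I$. It is genuine for $s=1$, and over $J$ it equals $\xi$ on some neighborhood of $L$. Inside that neighborhood choose a compact neighborhood $N$ as in the definition. Add open collars to get $N\subset U\subset U_1$ with $\overline U\subset U_1$, small enough that $\xi$ is genuine on $U_1$ and the family equals $\xi$ there over $J$.

On $U_1$ the family is genuine over $\partial Z$. By Theorem \ref{open} we can deform it there, relative to $\partial Z$, to a genuine family. After cutting off this deformation we may assume that $\xi_{t,s}$ is genuine on $U$ over all of $Z$.

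Over $J$ the inclusion $N\to U$ is a smooth embedding. By Proposition \ref{circles}, applied to each component, it extends to a family of smooth embeddings
\[
e_{t,s}:(N,\xi)\to(U,\xi_{t,s}).
\]
By topological isotopy extension with parameters \cite{EK}, \cite[\S6]{Sie}, there is a family of compactly supported homeomorphisms $h_{t,s}$ of $U$ which is the identity over $J$ and agrees with $e_{t,s}$ near $L$. Extend it to $M$ by the identity. Then
\[
h_{t,us}^*\,\xi_{t,s},\qquad u\in I,
\]
is a homotopy of families of tangential smoothings, constant over $S^{k-1}$. At $u=1$ the family equals $\xi$ near $L$ for all $(t,s)$. So it lies in $\cS(M-L)$.
\end{proof}

\section{Stabilization}\label{sec2}

\subsection{Dual spheres}\label{ss21}

\begin{defn}
A \emph{dual pair} $(a,b)$ in a formal manifold $M$ is a pair of smooth embedded 2-spheres with trivial normal bundles which meet transversely in exactly one point. We say that $M$ has \emph{infinite genus} if it is connected and every compact subset is disjoint from some dual pair.
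\end{defn}

In this subsection we write $\cS[L]$ for $\cS(M-L)$.

\begin{lem}\label{surger}
Let $M$ be any formal manifold.
\begin{enumerate}
\item If $(a,c)$ is a dual pair, then $(\cS[a],\cS[a\cup c])$ is trivial.
\item If $(a,c)$ and $(a',c)$ are dual pairs and $a\cap a'=\emptyset$, then $(\cS[a\cup a'],\cS[a\cup a'\cup c])$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a tubular neighborhood $S^2\times D^2$ of $a$ which meets $c$ in one fiber. Replace it by $D^3\times S^1$ to get a formal manifold $M'$, and let $C=0\times S^1$. Polar coordinates identify $M-a$ with $M'-C$. They identify $M-(a\cup c)$ with $M'-L$, where $L$ is a smooth disk with boundary $C$. Both $C$ and $L$ are thin. By Theorem \ref{thin}, the inclusions of $\cS(M'-L)$ and $\cS(M'-C)$ in $\cS(M')$ are both weak equivalences.

(2) Do the same surgery on both $a$ and $a'$. Now $C$ consists of two circles and $L$ is an annulus bounded by them. Again both are thin.
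\end{proof}

\begin{thm}[dual sphere theorem]\label{dual}
Let $(a,b)$ be a dual pair in a formal manifold $M$ of infinite genus. Then the inclusions $\cS[a\cup b]\subseteq\cS[a]\subseteq\cS(M)$ are weak equivalences.
\end{thm}

\begin{proof}
By Lemma \ref{surger} it suffices to treat the second inclusion.

We may assume that $\xi$ is genuine outside a small closed ball $D$ disjoint from $a\cup b$. To see this, take a connected open set $O$ with compact closure which contains $a\cup b$ and the set where $\xi$ is not genuine. Choose $y\in O-(a\cup b)$. Apply Theorem \ref{open} to $M-y$ with $A=(M-O)\cup a\cup b$, and cut off the deformation near $y$.

Let $\alpha:(D^k,S^{k-1})\to(\cS(M),\cS[a])$ be a map. Choose a dual pair $(a',b')$ disjoint from $a\cup b\cup D$ and from the support of $\alpha$. Then $\alpha$ maps into $(\cS[a'],\cS[a\cup a'])$.

Join $b$ to $b'$ by a smooth arc in $M-D$ which otherwise misses the four spheres. Let $c$ be the connected sum of $b$ and $b'$ along this arc. Then $(a,c)$ and $(a',c)$ are dual pairs. By the two parts of Lemma \ref{surger}, the inclusion
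\[
(\cS[a'\cup c],\cS[a\cup a'\cup c])\subseteq(\cS[a'],\cS[a\cup a'])
\]
is a weak equivalence on both terms. So $\alpha$ can be deformed, as a map of pairs, into the pair on the left. But we also have
\[
(\cS[a'\cup c],\cS[a\cup a'\cup c])\subseteq(\cS[c],\cS[a\cup c])\subseteq(\cS(M),\cS[a]).
\]
The middle pair is trivial by Lemma \ref{surger}(1) for the dual pair $(c,a)$. Hence $\alpha$ compresses into $\cS[a]$.
\end{proof}

\subsection{Simply connected ends}\label{ss22}

\subsubsection{Surgery along a hypersurface}

An exotic $S^3\times\RR$ need not contain a smooth 3-sphere separating its ends. We create one by surgery.

Let $V$ be a smooth simply connected spin 4-manifold, and let $Y$ be a closed connected smooth hypersurface in its interior. Then $Y$ separates $V$ and inherits a spin structure. By \cite{Kaplan} there is a framed link $\gamma\subset Y$ such that attaching 2-handles along $\gamma$ gives a cobordism $Q$ from $Y$ to $S^3$ over which this spin structure extends. Surgery on $\gamma$ in $V$ replaces a collar $Y\times[-1,1]$ by the double $Q\cup_{S^3}\overline Q$. We call this \emph{surgery along $Y$}. The result $V'$ is simply connected and spin, and it contains a smooth 3-sphere in place of $Y$. By van Kampen's theorem both sides of this sphere are simply connected.

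Let $a_1,\dots,a_n\subset V'$ be the 2-spheres created by the surgery. We identify $V-\gamma$ with $V'-\bigcup a_i$ by a diffeomorphism which is the identity outside the collar.

\begin{lem}\label{hyper}
Suppose that $V$ is also an open subset of a formal manifold $(M,\xi)$ of infinite genus. Assume that $\xi$ is genuine on $V$ and agrees with the given smooth structure of $V$ near the collar of $Y$. Let $M'$ be the result of surgery along $Y$. Then both inclusions
\[
\cS(M)\supseteq\cS(M-\gamma)\subseteq\cS(M')
\]
are weak equivalences.
\end{lem}

\begin{proof}
The first is covered by Theorem \ref{thin}. For the second, use the smooth structure $\xi$ on $V$. Since $V$ is simply connected, $\gamma$ is isotopic to a union of standard circles in disjoint balls. Surgery on such a circle forms the connected sum with an $S^2$-bundle over $S^2$ having $a_i$ as a fiber. These bundles are trivial because $V'$ is spin, a condition which does not depend on the smooth structure. So the $a_i$ belong to disjoint dual pairs $(a_i,b_i)$. Delete them one at a time using Theorem \ref{dual}.
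\end{proof}

\subsubsection{Removing an end}

\begin{prop}\label{end}
Let $M$ be a connected formal manifold. Let $R$ be a closed subset which is a smooth, simply connected, spin 4-manifold with one end and with boundary $S^3$. Put $M_0=M-R$. Suppose that every compact subset of $M$ is disjoint from some dual pair in $M_0$. Then $(\cS(M),\cS(M_0))$ is trivial.
\end{prop}

\begin{proof}
We first treat compact pieces. Let $P$ be a smooth simply connected spin cobordism from $S^3$ to $S^3$. Write $M_0P$ for the formal manifold obtained by attaching $P$ in place of $R$ and deleting the free boundary. We claim that $\cS(M_0)\to\cS(M_0P)$ is a weak equivalence.

If $P$ is a product, a smooth isotopy of the collar pulls any compact support into $M_0$, while fixing a given compact subset of $M_0$. This proves the claim in that case. By Theorem \ref{thin} the conclusion persists if we delete finitely many points from the product. Now suppose that $P$ is a twice punctured connected sum of copies of $S^2\times S^2$. Deleting the standard dual pairs from $P$ leaves a product minus finitely many points. So the claim follows from Theorem \ref{dual}.

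For general $P$, the intersection form of $P\cup\overline P$ is even and unimodular with signature zero, hence hyperbolic. By Wall's theorem \cite{Wall}, closed simply connected smooth 4-manifolds with isomorphic forms are stably diffeomorphic. So, for $P'=\overline P\#m(S^2\times S^2)$ with $m$ large, both $P\cup P'$ and $P'\cup P$ are of the type just considered. In the sequence
\[
\cS(M_0)\to\cS(M_0P)\to\cS(M_0PP')\to\cS(M_0PP'P)
\]
both composites of two consecutive maps are therefore weak equivalences. It follows that all three maps are. This proves the claim.

Now let $\alpha:(D^k,S^{k-1})\to(\cS(M),\cS(M_0))$ be a map. Since $R$ is simply connected with one end, it contains a closed connected smooth hypersurface $Y$ which separates that end from $\partial R$ and from the support of $\alpha$. Do surgery along $Y$, using a collar disjoint from this support. Then $\alpha$ lies in $\cS(M-\gamma)$. By Lemma \ref{hyper} it suffices to compress its image in $(\cS(M'),\cS(M_0))$.

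The region of $M'$ between $\partial R$ and the new 3-sphere is a simply connected spin cobordism $P$. The image of $\alpha$ lies in $(\cS(M_0P),\cS(M_0))$, and this pair is trivial by the claim.
\end{proof}

\subsection{The main smoothing theorem}\label{ss23}

\begin{thm}[main smoothing theorem]\label{main}
Let $M$ be a formal manifold of infinite genus. Then $\Sm_c(M)\to\Sm_c^f(M)$ is a weak equivalence. In particular, $\cS(M)$ is nonempty and weakly contractible.
\end{thm}

The proof uses the following lemma, which we prove afterwards.

\begin{lem}[fibration lemma]\label{fib}
Let $M$ have infinite genus, let $x\in M$ and put $M^\circ=M-x$. Let $\xi$ be a formal smoothing of $M^\circ$ over $Z$ which equals the given smoothing outside a compact subset of $M$ and is genuine on a punctured open ball $V$ about $x$. Then $\cS_Z(M^\circ)$ is a fibration.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
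Let $\xi_t$, $t\in D^k$, be a family of formal smoothings which is genuine over $S^{k-1}$ and equals the given smoothing outside a compact set $K$. We must deform it, with compact support and relative to $S^{k-1}$, to a genuine family.

Choose $x\notin K$ and a connected open set $O\supseteq K\cup x$ with compact closure. Apply Theorem \ref{open} to $M^\circ=M-x$ with $A=M-O$. This gives a family $\xi_{t,s}$ on $M^\circ$ over $Z=D^k\times I$, constant near $A$, which begins with $\xi_{t,0}=\xi_t$ and is genuine over
\[
J'=D^k\times1\cup S^{k-1}\times I.
\]
We have no control over this family near $x$.

On a punctured ball $V_1\subset O-K$ about $x$, the family is genuine over all of $\partial Z$. Apply Theorem \ref{open} again, to $V_1$ and relative to $\partial Z$. Cut off the resulting deformation by a function which is $1$ near $x$. The family is unchanged over $\partial Z$, and it is now genuine over all of $Z$ on a smaller punctured ball $V$.

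By Lemma \ref{fib}, $\cS_Z(M^\circ)$ is a fibration. Over $J'$ it has the section given by constant paths. Extend this section to $Z$ and restrict it to $D^k\times0$. The result is a deformation of $\xi_t$ to a genuine family, constant over $S^{k-1}$ and with compact support in $M^\circ$. It extends over $x$ by the constant deformation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fib}]
The question is local on $Z$, so we work near a point $z_0$. The manifold $V$ is homeomorphic to $S^3\times\RR$, hence simply connected and spin. Choose a closed connected hypersurface $Y\subset V$ which is smooth for $\xi_{z_0}$ and separates the two ends. By Lemma \ref{LT} we may shrink $Z$ and change coordinates in $V$ so that $\xi$ is a constant family near a closed collar of $Y$.

Surgery along $Y$ changes only this collar. So it can be done for all $z$ at once, giving a manifold $M'$ with a formal smoothing over $Z$. Let $R\subset M'$ be the closed region which is bounded by the new 3-sphere and contains the end at $x$. Put $M_0=M'-R$. By Lemma \ref{micro} we have maps of microfibrations
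\[
\cS_Z(M^\circ)\longleftarrow\cS_Z(M^\circ-\gamma)\longrightarrow\cS_Z(M')\longleftarrow\cS_Z(M_0).
\]
On each fiber the first two maps are weak equivalences by Lemma \ref{hyper}. For each $z$ the region $R$ is smooth, simply connected and spin, with one end. Also $M_0$ contains all dual pairs of $M$ which lie outside a fixed compact set. So the third map is a weak equivalence on each fiber by Proposition \ref{end}.

On $M_0$ the family is constant outside a compact set, because it is constant near the 3-sphere and outside a compact subset of $M$. Hence $\cS_Z(M_0)$ is a fibration by Lemma \ref{micro}. Three applications of Lemma \ref{compare}(2) show that $\cS_Z(M^\circ)$ is a fibration.
\end{proof}

\subsection{Bundles and embeddings}\label{ss24}

We will use one standard fact. A smoothing of a bundle with compact fibers, fixed near the boundary, makes it a smooth bundle. Smooth bundles over $B\times I$ are products, so a path of such smoothings is induced by a fiberwise topological isotopy relative to the boundary.

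\begin{proof}[Proof of Theorem \ref{A}]
Let $E_\infty$ be the fiberwise interior of $\bigcup_gE_g$. Its fibers are formal manifolds of infinite genus. Every compact subset lies in the interior of some $E_g$. So $\colim_g\cS_B(E_g)$ is the space of compactly supported fiberwise tangential smoothings of $E_\infty$.

A map of $S^{j-1}$ into this space, $j\ge0$, is a family of tangential smoothings over $B\times S^{j-1}$. We extend it over $\tau\times D^j$ for the simplices $\tau$ of $B$ in order of dimension. Over $\tau$ the bundle is topologically a product $\tau\times M$. The space over $\tau$ of tangential smoothings of $M$ is a microfibration by Lemma \ref{micro}. Its fibers are nonempty and weakly contractible by Theorem \ref{main}. So the extension exists by Lemma \ref{compare}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Part (1) says that the space in Theorem \ref{A} is nonempty. For (2), linearize $E$ by its own smooth structure $\sigma$, and let $\sigma'$ be the smooth structure of $E'$. The constant path at $\sigma$ and the given path from $\sigma$ to $f^*\sigma'$ are two points of $\cS_B(E)$. They are joined in some $\cS_B(E_g)$. Taking endpoints gives a path of smoothings of $E_g$ from $\sigma$ to $f^*\sigma'$. This path is induced by an isotopy, whose composition with $f$ ends at a diffeomorphism.
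\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By the fact above, the left side is the direct limit of the spaces of smoothings of $X_g$ relative to the boundary. So the two sides are $\Sm_c(M)$ and $\Sm^f_c(M)$, where $M$ is the interior of $\bigcup_gX_g$. Apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The condition is necessary, since an isotopy pulls $TX_g$ back to a homotopy of linearizations of $N$.

For the converse, let $M$ be the interior of $\bigcup_gX_g$, with its smooth structure $\sigma$. Identify $N$ with $e_0(N)$ and write $\sigma_N$ for its own smooth structure. By isotopy extension, $e_t=h_t$ near $N$ for a family of compactly supported homeomorphisms $h_t$ of $M$. Put $\sigma_t=h_t^*\sigma$. Over $S^{k-1}$ this equals $\sigma_N$ near $N$.

Cutting off the given homotopy of linearizations deforms $\sigma_t$, relative to $S^{k-1}$, to a formal family which equals $\sigma_N$ near $N$. The complement $M-N$ has infinite genus. By Theorem \ref{main} for $M-N$, we can deform further to a genuine family $\sigma_t'$ which still equals $\sigma_N$ near $N$.

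Now $\sigma_t$ and $\sigma'_t$ are formally homotopic relative to $S^{k-1}$. By Theorem \ref{main} for $M$, they are homotopic in $\Sm_c(M)$ relative to $S^{k-1}$. This homotopy is induced by compactly supported isotopies $f_{t,s}$ with $f_{t,1}^*\sigma_t=\sigma'_t$, which are the identity for $s=0$ and over $S^{k-1}$. The embeddings $h_tf_{t,s}|N$ all lie in some $X_g$, and they give the required isotopy.
\end{proof}

\end{document}
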